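# Symmetric differentials and finite monodromy in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a characteristic $p$ analogue of the theorem of Brunebarbe, Klingler and Totaro on symmetric differentials and the fundamental group. If a smooth projective variety over a finite field has no non-zero symmetric differential, then every stratified bundle on it, over any algebraically closed field, has finite monodromy. The same holds for convergent isocrystals, and for representations of the geometric fundamental group over local fields of residue characteristic $p$. No Frobenius structure is assumed.

## 1. Introduction

Let $X$ be a smooth projective variety. Esnault asked whether, over $\mathbb C$, the fundamental group of $X$ is finite when the following condition holds:

> $\mathfrak S$: $\ H^0(X,S^m\Omega^1_X)=0$ for all $m>0$.

Brunebarbe, Klingler and Totaro [BKT13] proved that under $\mathfrak S$ every linear representation of this group has finite image. In particular every flat connection is *isotrivial*, that is, trivial on a finite étale cover. Their proof combines the curvature of period domains with two earlier analytic theorems: $\mathfrak S$ forces semisimple representations to be rigid [Ara02], and to be bounded over local fields [Ktz97], [Zuo96].

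In this paper we study the same question in characteristic $p$, where these tools are not available. From now on $X$ is smooth, projective and geometrically connected over a finite field $k$ of characteristic $p$, and $\Gamma=\pi_1(X_{\bar k})$. The counterpart of a flat connection is a *stratified bundle*, that is, an $\mathcal O$-coherent $\mathcal D$-module.

**Theorem 1.1.** *Suppose $X$ satisfies $\mathfrak S$, and let $k'\supset k$ be algebraically closed. Then every stratified bundle on $X_{k'}$ is isotrivial.*

A stratified bundle defined over $k$ itself is always isotrivial, by Esnault and Kisin [EK18, Thm. 1.3] (see also [BK08]). Over $\bar k$ this fails already on an ordinary elliptic curve. Esnault and Mehta [EM10] showed that stratified bundles are trivial when $\Gamma$ is trivial. Here we assume nothing about $\Gamma$, and we obtain the following information about it.

**Theorem 1.2.** *Suppose $X$ satisfies $\mathfrak S$. Let $K$ be a complete discretely valued field whose residue field is algebraic over $\mathbb F_p$. Then every continuous representation $\Gamma\to \mathrm{GL}_r(K)$ has finite image.*

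**Theorem 1.3.** *Suppose $X$ satisfies $\mathfrak S$. Then every convergent isocrystal on $X/W(k)$ becomes trivial on a finite étale cover of $X_{\bar k}$.*

The closest earlier results on isocrystals that we know assume $\mu_{\max}(\Omega^1_X)\le 0$. In that case convergent isocrystals are trivial if $\Gamma=1$ [ES18], and $F$-isocrystals have constant slopes [Hyp, Thm. C].

Theorem 1.3, and the case $\operatorname{char}K=0$ of Theorem 1.2, use Kedlaya's theorem on crystalline companions, which we cite from the preprint [Ked26]. Our other results do not depend on it. All three theorems rest on the following rigidity statement, whose terms are recalled in 2.4.

**Theorem 1.4.** *Suppose $X$ satisfies $\mathfrak S$. Then $X_{\bar k}$ carries only finitely many stable numerically flat bundles of each rank.*

In §2 we show that, under $\mathfrak S$, Frobenius-linear maps between finitely many sheaves act nilpotently on symmetric differentials with values in those sheaves. In §3 we apply this to Taylor series, and prove that stratified bundles over $k((t))$ and convergent isocrystals have $\mathcal D$-stable lattices. This replaces the theorem of Katzarkov and Zuo. We deduce Theorems 1.4 and 1.1 in §4, and Theorems 1.2 and 1.3 in §5. We repeatedly use that a bounded family of sheaves has finitely many members over a finite field, an idea used in [LS77], [BK08] and [EK18].

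## 2. Frobenius-linear maps on varieties which satisfy $\mathfrak S$

**2.1.** We assume in §§2–5 that $X$ satisfies $\mathfrak S$. This condition is invariant under extension of the ground field. It passes to connected finite étale covers, since the product of the conjugates of a symmetric differential on a Galois cover descends.

Let $k=\mathbb F_q$ with $q=p^a$, and let $d=\dim X$. We write $F$ for the $q$-power Frobenius of $X$, and also for $F\times\mathrm{id}$ on $X\times_kS$. Stability means geometric slope stability for a fixed $\mathcal O_X(1)$. Torsion-free sheaves with given Hilbert polynomial and $\mu_{\max}$ bounded above form a bounded family [Lan04a, Thm. 4.2]. Hence only finitely many of them are defined over $k$.

An open subset is *big* if its complement has codimension at least $2$. An additive map $\Phi$ of $\mathcal O$-modules is *$q$-linear* if $\Phi(fw)=f^q\Phi(w)$. We extend such a map to tensor products with $S^\bullet\Omega^1$ by $\Phi(w\otimes\omega)=\Phi(w)\otimes\omega^q$.

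**Lemma 2.2.** *Let $W$ be a vector bundle of rank $h$ on a big open $U\subset X$, and let $\Phi_1,\dots,\Phi_h$ be $q$-linear endomorphisms of $W$. If $m>0$ and $\theta\in H^0(U,W\otimes S^m\Omega^1)$, then $\Phi_h\cdots\Phi_1\theta=0$.*

*Proof.* Let $\kappa=k(u_1,\dots,u_h)$, and let $T$ be the total space of the tangent bundle of $U_\kappa$. By $\mathfrak S$ we have $H^0(T,\mathcal O_T)=\kappa$. Extend the $\Phi_i$ to $q$-linear endomorphisms of $W_T$, and put $\Phi=\sum u_i\Phi_i$.

Each $\theta_j=\Phi^j\theta$ is a section of $W_T$, homogeneous of degree $mq^j$ along the fibres. The coefficient of $u_hu_{h-1}^q\cdots u_1^{q^{h-1}}$ in $\theta_h$ is $\Phi_h\cdots\Phi_1\theta$. So it suffices to prove $\theta_h=0$.

Let $j\le h$ be minimal such that $\theta_j=\sum_{i<j}c_i\theta_i$ with $c_i\in\kappa(T)$. Let $z$ be a root of $Z^{q^j}-\sum c_iZ^{q^i}$. Define a linear form $\lambda$ on the $\kappa(T)$-span of the $\theta_i$ by $\lambda(\theta_i)=z^{q^i}$ for $i<j$. Then $\lambda(\Phi w)=\lambda(w)^q$, so $\lambda(\theta_i)=z^{q^i}$ for all $i$.

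Over any local ring of $T$, the $\theta_i$ generate a finite module. Hence so do the $z^{q^i}$. At a point of codimension one, this forces $z$ to be integral. As this holds for every root, the $c_i$ are regular on $T$, and so constant. Comparing degrees gives $\theta_j=0$. $\square$

**Proposition 2.3.** *Let $\mathcal S$ be a finite set of torsion-free coherent sheaves of rank $r$ on $X$. There is an integer $L$ with the following property.*

*Let $U$ be a big open on which the members of $\mathcal S$ are locally free, and let $I$ be the ideal of the diagonal of $U\times U$. Let $B_i,C_i\in\mathcal S$ for $0\le i\le L$, with $q$-linear maps $B_i\to B_{i-1}$ and $C_i\to C_{i-1}$. If a section $e$ of $(B_L\boxtimes C_L)/I^N$ vanishes modulo $I$, then its image in $(B_0\boxtimes C_0)/I^{q^LN}$ is zero.*

*Proof.* Let $h$ be the rank of $W=\bigoplus_{B,C\in\mathcal S}B\otimes C$, and put $L=(2r+1)h$. Let $B_i'$ be the $k(X)$-span of the image of $B_L$ in the generic fibre of $B_i$, and define $C_i'$ likewise. The integer $\dim B_i'+\dim C_i'$ is monotone in $i$ and lies in $[0,2r]$. So it is constant on some interval $[j,j+h]$. In particular
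$$F^{h*}(B'_{j+h}\otimes C'_{j+h})\to B'_j\otimes C'_j$$
is injective.

Suppose the image $e'$ of $e$ in $(B_{j+h}\boxtimes C_{j+h})/I^{q^{L-j-h}N}$ is non-zero. Its leading term is a non-zero section $\theta$ of $B_{j+h}\otimes C_{j+h}\otimes S^m\Omega^1$ on $U$, with $m>0$. At the generic point of the diagonal, $e'$ lies in the direct summand defined by $B'_{j+h}\boxtimes C'_{j+h}$. So $\theta$ lies generically in $B'_{j+h}\otimes C'_{j+h}\otimes S^m\Omega^1$, and is not killed by the next $h$ maps. Extending these maps by zero to $W$ contradicts Lemma 2.2. $\square$

**2.4.** A vector bundle is *numerically flat* if its Chern classes are numerically trivial and all its Frobenius pullbacks are semistable. This property is preserved by duals and tensor products [Lan11].

**Corollary 2.5.** *If $W$ is a numerically flat bundle on $X_{\bar k}$, then $H^0(W\otimes S^m\Omega^1)=0$ for $m>0$.*

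*Proof.* We may assume that $W$ is defined over $k$. By 2.1, the $F^{i*}W$ fall into finitely many isomorphism classes. Apply Lemma 2.2 to the direct sum of these classes, and to the canonical $q$-linear maps $F^{i*}W\to F^{(i+1)*}W$. These maps are injective after tensoring with $S^\bullet\Omega^1$. $\square$

## 3. $\mathcal D$-stable lattices

**3.1.** We treat two cases together.

* **(e)** $O=k[[t]]$, $\pi=t$, and $M$ is a stratified bundle on $X_{k((t))}$.
* **(m)** $O=W(k)$, $\pi=p$, and $M$ is a convergent isocrystal on $X/O$.

In both cases there are objects $M_i$ of the same kind with $M_0=M$ and $M_{i-1}\cong F^*M_i$. See [Gie75, Thm. 1.3] and [Ogu84, Cor. 4.10].

Choose a smooth formal lift $\mathfrak U$ over $O$ of an affine open of $X$, with étale coordinates $x_1,\dots,x_d$. In case (e) we take the constant lift, with coordinates coming from $X$. Let $\varphi$ be the $O$-linear lift of $F$ with $\varphi(x_j)=x_j^q$. Let $R$ be the completed local ring of $\mathfrak U$ at its generic point. This is a discrete valuation ring, whose valuation we denote by $v$.

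The generic fibre $V_i$ of $M_i$ is an $R[1/\pi]$-vector space, of dimension $r$ say, and $V_0=\varphi^{i*}V_i$. The ring $\mathcal D=\bigoplus_\nu R\,\partial^{[\nu]}$ of divided power differential operators acts on $V_i$. We write $\mathcal D_{\le n}$ for the operators of order at most $n$.

For a lattice $\Lambda\subset V_0$, let $c(n)$ be the least integer $c$ such that $\pi^c\mathcal D_{\le n}\Lambda\subset\Lambda$. In case (m), convergence gives $c(n)=o(n)$.

**Theorem 3.2.** *The function $c(n)$ is bounded. Equivalently, $V_0$ contains a $\mathcal D$-stable lattice.*

**3.3.** Call a lattice $B\subset V_i$ *admissible* if it is stable under the $\partial/\partial x_j$. The sections of $M_i$ which lie in $B$ then form a coherent sheaf with connection on $X_O$ in case (e), and a coherent crystal on $X/O$ in case (m). Its reduction $\bar B$ modulo $\pi$ is a torsion-free sheaf with connection on $X$. These notions do not depend on $\mathfrak U$ or on the coordinates.

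Let
$$\mathcal D^{(i)}=\sum_\nu R\,\lfloor\nu/q^i\rfloor!\,\partial^{[\nu]},\qquad \lfloor\nu/q^i\rfloor!=\prod_j\lfloor\nu_j/q^i\rfloor!,$$
be the image in $\mathcal D$ of Berthelot's ring of level $ai$. Then $\mathcal D^{(i)}\Lambda$ is a lattice: the sum is finite in case (e), and $c(n)=o(n)$ in case (m). By Frobenius descent [Ber00, Thm. 2.3.6], the map $B\mapsto\varphi^{i*}B$ is a bijection from admissible lattices in $V_i$ to $\mathcal D^{(i)}$-stable lattices in $V_0$.

Replacing $\Lambda$ by $\mathcal D^{(0)}\Lambda$, we assume that $\Lambda$ is admissible. Define admissible lattices $A_i,B_i\subset V_i$ by
$$\varphi^{i*}A_i=\mathcal D^{(i)}\Lambda,\qquad \varphi^{i*}B_i=\{y\in V_0:\mathcal D^{(i)}y\subset\Lambda\}.$$
Thus $B_i$ is the largest admissible lattice with $\varphi^{i*}B_i\subset\Lambda$. The dual $C_i=A_i^\vee$ has the same description in terms of $M^\vee$ and $\Lambda^\vee$. We have $\varphi^*B_i\subset B_{i-1}$ and $\varphi^*C_i\subset C_{i-1}$. These inclusions induce $q$-linear maps $\bar B_i\to\bar B_{i-1}$ and $\bar C_i\to\bar C_{i-1}$.

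**Lemma 3.4.** *The sheaves $\bar B_i$ and $\bar C_i$, for $i\ge0$, fall into finitely many isomorphism classes.*

*Proof.* By duality it suffices to treat the $\bar B_i$. Two admissible lattices with $\pi B\subset B'\subset B$ have reductions with the same class in $K_0(X)$. Hence so do any two admissible lattices in the same space. It follows that $\mathrm{ch}_j(\bar\Lambda)=q^{ij}\,\mathrm{ch}_j(\bar B_i)$ numerically, for all $i$. Denominators being bounded, these classes are numerically trivial for $j>0$. So the Hilbert polynomial of $\bar B_i$ is independent of $i$, and by 2.1 it remains to bound $\mu_{\max}(\bar B_i)$. Below, $\gamma$ and $\gamma'$ depend only on $X$, $\mathcal O_X(1)$ and $r$.

Let $G$ be the first non-zero step of the Harder–Narasimhan filtration of $\bar B_i$ which is stable under the connection. Each earlier non-zero step $G'$ has a non-zero linear map to $(\bar B_i/G')\otimes\Omega^1$. This bounds the gaps between the slopes of $G$, so $\mu_{\min}(G)\ge\mu_{\max}(\bar B_i)-\gamma$.

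The preimage $B'$ of $G$ in $B_i$ is admissible, and $\pi^{-1}B'$ strictly contains $B_i$. By maximality of $B_i$, the map $F^{i*}G\to\bar\Lambda$ is non-zero. On the other hand, $\mu_{\min}(F^{i*}G)\ge q^i(\mu_{\min}(G)-\gamma')$ by [Lan04a, Cor. 2.5]. Hence
$$\mu_{\max}(\bar B_i)\le q^{-i}\mu_{\max}(\bar\Lambda)+\gamma+\gamma'.\qquad\square$$

In case (e) the function $c$ may a priori grow arbitrarily fast. The next lemma replaces convergence. Its proof is a variant of the $p$-adic criterion for order sequences in [SV86].

**Lemma 3.5.** *In case (e), suppose that $c$ is unbounded, and let $g>0$. Then there are integers $m$ with $c(m)$ arbitrarily large and $c(m+g)=c(m)$.*

*Proof.* Take $j$ large, put $c=c(p^j-1)$, and let $m$ be minimal with $c(m)=c$. We show that the sum of the base $p$ digits of $m$ is less than $r$. Then $m\le p^j-p^{j-r+1}$, and the lemma follows.

Put $R'=R[\xi_1,\dots,\xi_d]_{(t)}$ and $\Lambda'=\Lambda\otimes R'$. The operators $D_n=\sum_{|\nu|=n}\xi^\nu\partial^{[\nu]}$ preserve $R'$ and obey the Leibniz rule. They satisfy $D_nD_{n'}=\binom{n+n'}{n}D_{n+n'}$. By the choice of $m$, there is $y\in\Lambda$ with $t^cD_my\notin t\Lambda'$, whereas
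$$t^cD_ny\in t\Lambda'\quad(n<m),\qquad t^cD_ny\in\Lambda'\quad(n<p^j).$$
The module $P=\sum_{n<p^j}R'D_ny$ is stable under $D_n$ for $n<p^j$, by Lucas's theorem. The space $P/tP$ has dimension at most $r$.

Suppose the digit sum of $m$ is at least $r$. Then there are integers $m_0<\dots<m_r=m$ with $\binom m{m_i}$ prime to $p$. The $D_{m_i}y$ are linearly dependent in $P/tP$, so for some $i$ we have
$$D_{m_i}y\in tP+\sum_{n<m_i}R'D_ny.$$
Applying $D_{m-m_i}$ gives $D_my\in tP+\sum_{n<m}R'D_ny$. Hence $t^cD_my\in t\Lambda'$, a contradiction. $\square$

*Proof of Theorem 3.2.* Suppose $c$ is unbounded. Let $L$ be given by Proposition 2.3 for the finite set of Lemma 3.4. Put $Q=q^L$ and $D=pQ$.

Let $T_j=1\otimes x_j-x_j\otimes1$. The Taylor isomorphism
$$\varepsilon_i(1\otimes y)=\sum_\nu\partial^{[\nu]}y\otimes T^\nu$$
is a section of $M_i\boxtimes M_i^\vee$ on the formal neighbourhood of the diagonal. Let $G=\sum G_\nu T^\nu$ be the matrix of $\varepsilon_L$, using a basis of $A_L$ for the source and a basis of $B_L$ for the target. In the pulled back bases of $\varphi^{L*}A_L$ and $\varphi^{L*}B_L$, the matrix of $\varepsilon_0$ is
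$$G^\varphi=\sum_\nu\varphi^L(G_\nu)\,\varphi^L(T)^\nu,\qquad \varphi^L(T_j)=(x_j+T_j)^Q-x_j^Q.$$
An operator $P$ maps $\varphi^{L*}A_L$ into $\varphi^{L*}B_L$ if and only if $\mathcal D^{(L)}P\,\mathcal D^{(L)}\Lambda\subset\Lambda$.

We claim that there are integers $m$, with $c=c(m)$ arbitrarily large, such that for $N=\lfloor m/Q\rfloor+1$:

1. $\pi^cG_\nu$ is integral for $|\nu|<N$;
2. for $|\nu|\ge N$, the coefficients of degree at most $m$ in $\pi^c\varphi^L(G_\nu)\varphi^L(T)^\nu$ are divisible by $\pi$.

*Case (e).* Here $\mathcal D^{(L)}\subset\mathcal D_{\le dD}$. By Lemma 3.5, choose $m$ with $c(m+2dD)=c(m)$. Then $\pi^cG^\varphi$ is integral in degrees at most $m$. Since $\varphi^L(T_j)=T_j^Q$ and $Q(N-1)\le m<QN$, both assertions follow.

*Case (m).* Take $s>0$ with $s(2dD+Q)<1$. Choose $m$ minimizing $sm-c(m)$, and let $w=sm-c$ be the minimum. It exists because $c(n)=o(n)$. As $c$ is unbounded, $c(m)\to\infty$ when $s\to0$.

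For $P=\sum a_\nu\partial^{[\nu]}$, put $u(P)=\min(v(a_\nu)-s|\nu|)$. Then
$$u(PP')\ge u(P)+u(P'),\qquad P\Lambda\subset p^{\lceil w+u(P)\rceil}\Lambda.$$
Since $v(\lfloor\nu_j/Q\rfloor!)\ge\lfloor\nu_j/D\rfloor$ and $sD<1$, we have $u\ge-dDs$ on $\mathcal D^{(L)}$.

Put $w_s(\sum a_\nu T^\nu)=\min(v(a_\nu)+s|\nu|)$. The preceding estimates give $w_s(G^\varphi)\ge w-2dDs$. Now $\varphi^L(T_j)-T_j^Q$ is divisible by $pT_j$, and $Qs<1$. Therefore $w_s(G^\varphi)=w_{Qs}(G)$, and
$$v(p^cG_\nu)\ge-s\,(2dD+Q|\nu|-m).$$
For $|\nu|<N$ the right side exceeds $-1$, which gives (1). For $|\nu|\ge N$, put $b=\lceil|\nu|-m/Q\rceil\ge1$. The right side exceeds $-b$, and the coefficients of degree at most $m$ in $\varphi^L(T)^\nu$ are divisible by $p^b$. This gives (2), and proves the claim.

Choose $m$ so that also $\pi^cA_L\subset\pi B_L$. Let $U$ be a big open on which all the sheaves considered are locally free. By (1), $\pi^c\varepsilon_L$ is integral modulo $I^N$ at the generic point, hence over $U$. Its reduction modulo $\pi$ is a section $e$ of $(\bar B_L\boxtimes\bar C_L)/I^N$ which vanishes modulo $I$.

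In case (m), the sections defined by different local lifts glue. Indeed, an isomorphism of lifts transports the lattices and the Taylor isomorphism, and induces the identity modulo $p$.

By (2), the image of $e$ in $(\bar\Lambda\boxtimes\overline{\Lambda^\vee})/I^{m+1}$ is the reduction of $\pi^c\varepsilon_0$. This is non-zero by the definition of $c(m)$. As $m<QN$, we have contradicted Proposition 2.3. $\square$

## 4. Stratified bundles on varieties which satisfy $\mathfrak S$

**Lemma 4.1.**

1. *Every numerically flat bundle on $X_{\bar k}$ becomes trivial on a finite étale cover.*
2. *A vector bundle on $X_{k[[t]]}$ with numerically flat special fibre has a stratification relative to $k[[t]]$.*

*Proof.* Consider the bundles of rank $r$ on $X_{k[t]/t^n}$ whose reduction modulo $t$ is numerically flat. By 2.1, and the finiteness of $H^1$ of a coherent sheaf, they fall into finitely many isomorphism classes.

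We claim that $F^*$ is fully faithful on them. Factor $F$ into $a$ relative Frobenius maps between twists of $X$, all of which satisfy $\mathfrak S$. At each step, the obstruction to a morphism $E\to E'$ between pullbacks being horizontal lies in $H^0(\mathcal Hom(E,E')\otimes\Omega^1)$. This group vanishes by Corollary 2.5 and dévissage. The claim follows by Cartier descent.

Thus $F^*$ permutes our finite set. For $n=1$ every member is therefore Frobenius periodic, and so is trivialized by a finite étale cover [LS77, Satz 1.4]. Enlarging $k$ gives (1).

For $E$ as in (2), write $E/t^n\cong F^*E'_n$. By full faithfulness the $E_n'$ form a compatible system. They algebraize to a bundle $E'$ with numerically flat special fibre and $F^*E'\cong E$. Iterating gives (2). $\square$

**4.2.** Let $\mathcal M$ be the moduli scheme over $\bar k$ of stable bundles of rank $r$ with numerically trivial Chern classes. It is quasi-projective [Lan04b]. Theorem 1.4 follows from the next statement.

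**Theorem 4.3.** *Every numerically flat point of $\mathcal M$ is isolated.*

*Proof.* Suppose not. Choose a suitable curve in the Quot scheme of which $\mathcal M$ is a quotient, and enlarge $k$. We obtain a smooth projective curve $S/k$, an open $S^\circ\subset S$, and a family $\mathcal E$ of stable bundles on $X\times S^\circ$ with two properties. The map $S^\circ_{\bar k}\to\mathcal M$ is non-constant, and $\mathcal E_{s_0}$ is numerically flat for some $s_0\in S^\circ(k)$. Let $E$ be the generic fibre, a bundle on $X_{k(S)}$.

By Lemma 4.1, $E$ has a stratification over the completion of $k(S)$ at $s_0$. By Corollary 2.5 and semicontinuity,
$$H^0(\mathcal End\,E\otimes S^m\Omega^1)=0\qquad(m>0).$$
So on each infinitesimal neighbourhood of the diagonal there is at most one isomorphism $p_2^*E\cong p_1^*E$ extending the identity. Such an isomorphism is the solution of a system of linear equations over $k(S)$. The stratification is therefore defined over $k(S)$.

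By Theorem 3.2, for every closed point $s\in S$ there is a $\mathcal D$-stable lattice $\Lambda_s$ for $E$ at the generic point of $X\times s$. Its reduction is a stratified bundle over the finite field $k(s)$. It is isotrivial by [EK18, Thm. 1.3], and hence semistable of degree $0$.

If $s\in S^\circ$, scale $\Lambda_s$ so that it lies in $\mathcal E$ and the map $\bar\Lambda_s\to\mathcal E_s$ is non-zero. Since $\mathcal E_s$ is stable of degree $0$, this map is generically an isomorphism. So $\Lambda_s$ is the lattice defined by $\mathcal E$. It follows that $\mathcal E$ is a module over $\mathcal D_{X\times S^\circ/S^\circ}$. Using the $\Lambda_s$ at the finitely many remaining points, we extend it to an $\mathcal O$-coherent $\mathcal D_{X\times S/S}$-module on $X\times S$.

Let $H$ be a sufficiently ample line bundle on $S$, and put $P=p_{X*}(\mathcal E\otimes H)$. The differential operators along $X$ are $\mathcal O_S$-linear, so $P$ is a stratified bundle on $X$. The map $p_X^*P\to\mathcal E\otimes H$ is surjective and $\mathcal D$-linear. Hence every $\mathcal E_s$ with $s\in S^\circ(\bar k)$ is a quotient of $P_{\bar k}$ as a stratified bundle.

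Each $\mathcal E_s$ is an irreducible stratified bundle, because it is stable and stratified bundles have degree $0$. As $P_{\bar k}$ has finite length, the $\mathcal E_s$ fall into finitely many isomorphism classes. This is a contradiction. $\square$

*Proof of Theorem 1.1.* Write the stratified bundle as a sequence $(E_i)$ with $E_{i-1}\cong F^*E_i$. We may discard finitely many terms. By [EM10, Prop. 2.3] it is then a successive extension of stratified bundles all of whose terms are stable.

Suppose first that all the $E_i$ are stable. Let $z_i$ be the point of the scheme $\mathcal M$ underlying $[E_i]\in\mathcal M(k')$. For large $n$, the closure $Z$ of $\{z_i:i\ge n\}$ is independent of $n$. Pullback by $F$ is defined on an open subset of $\mathcal M$ and sends $z_{i+1}$ to $z_i$. So it induces a dominant rational self-map of $Z$.

By Hrushovski's theorem [Var18, Cor. 0.2], applied as in [EM10, Thm. 3.14], the periodic $\bar k$-points of this map are dense in $Z$. They are numerically flat, so Theorem 1.4 shows that $Z$ is a finite set of numerically flat points. By Lemma 4.1, one finite étale cover trivializes $E_i$ for all large $i$, and hence for all $i$. The stratified bundle is then trivial on that cover [Gie75, Prop. 1.7].

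It remains to treat extensions. On a connected finite étale cover $Y$ of $X_{k'}$, stratified extensions of $\mathcal O$ by $\mathcal O$ are classified by
$$\varprojlim_F H^1(Y,\mathcal O_Y)=H^1(Y_{\text{ét}},\mathbb F_p)\otimes k'$$
(see the proof of [EM10, Prop. 2.4]). These classes vanish on a further finite étale cover. We conclude by induction on the number of factors. $\square$

## 5. Representations and isocrystals

**5.1.** The group $\Gamma$ is topologically finitely generated. A finite étale cover of $X_{\bar k}$ has no non-zero $1$-form, so its Albanese variety is trivial [Igu55]. By [KL81], every open subgroup of $\Gamma$ then has finite abelianization. Hence a virtually solvable profinite quotient of $\Gamma$ is finite. In particular, a continuous representation has finite image as soon as its semisimplification does.

**Proposition 5.2.** *Theorem 1.2 holds when $\operatorname{char}K=p$.*

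*Proof.* It suffices to consider $\rho:\Gamma\to\mathrm{GL}_r(A)$ with $A=\bar k[[t]]$. By étale descent, $\rho\bmod t^n$ defines a stratified bundle $E_n$ on $X_{A/t^n}$. The $E_n$ and their Frobenius descents algebraize to a stratified bundle $E$ on $X_A$.

By Theorem 1.1, the geometric generic fibre of $E$ is trivialized by a connected finite étale cover $Y\to X_{\bar k}$. So the $A$-module
$$H^0(Y_A,E)=\varprojlim H^0(Y_{A/t^n},E_n)=(A^r)^{\pi_1(Y)}$$
has rank $r$. Hence $\rho$ is trivial on $\pi_1(Y)$. $\square$

**Lemma 5.3.** *An irreducible convergent $F$-isocrystal on $X$, with coefficients in a finite extension of $\mathbb Q_p$, is isoclinic.*

*Proof.* Forget the coefficients, and let $\Phi$ be the $q$-Frobenius structure. Let $\mathcal B$ be the crystal defined by a $\mathcal D$-stable lattice (Theorem 3.2). Its reduction is a stratified bundle, so $\mathcal B$ is locally free.

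For $j,n\ge1$, scale $\wedge^j\Phi^n$ by a power of $p$ so that it maps $\wedge^jF^{n*}\mathcal B$ into $\wedge^j\mathcal B$ and is non-zero modulo $p$. Its reduction is a non-zero morphism of stratified bundles, so it vanishes at no point. Hence the Hodge polygon of $\Phi^n$ is the same at all points of $X$.

Letting $n\to\infty$, the Newton polygon is constant [Kat79, Cor. 1.4.4]. So there is a canonical slope filtration on $X$ [Ked22, Cor. 4.2]. It is stable under the coefficients, and by irreducibility it has one step. $\square$

**5.4.** We use the following part of [Ked26, Thm. 0.1.1], which builds on work of Abe, Deligne, Drinfeld, Esnault and Lafforgue. Let $\mathcal F$ be an irreducible overconvergent $F$-isocrystal on $X$, with $\bar{\mathbb Q}_p$-coefficients and determinant of finite order. Then:

* the characteristic polynomials of Frobenius at closed points have coefficients in one number field;
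* their roots have absolute value $1$ at all archimedean places and at all finite places not above $p$;
* at each place above $p$ there is an irreducible overconvergent $F$-isocrystal, with determinant of finite order, having these characteristic polynomials.

**Proposition 5.5.** *Theorem 1.2 holds when $\operatorname{char}K=0$.*

*Proof.* Let $\bar D$ be an $r$-dimensional determinant of $\Gamma$, in the sense of [Che14], over a finite field of characteristic $p$. Its universal deformation ring $R_{\bar D}$ is noetherian [Che14, Prop. 3.7]. It is topologically generated by the coefficients of characteristic polynomials. We first show that it is finite over $\mathbb Z_p$.

Otherwise there is a local homomorphism $R_{\bar D}\to k_1[[t]]$, with $k_1$ finite, whose image is not contained in $k_1$. The resulting determinant comes from a semisimple representation over an algebraic closure of $k_1((t))$ [Che14, Thm. 2.12]. This representation factors through the universal Cayley–Hamilton algebra, which is finite over $R_{\bar D}$ [WE18, Prop. 3.6]. It is therefore continuous and defined over a finite extension of $k_1((t))$. By Proposition 5.2 it has finite image. So its characteristic polynomials have coefficients in $k_1$, a contradiction.

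It follows that the semisimplification of any representation as in the theorem is defined over a finite extension of $\mathbb Q_p$. By 5.1 we may assume that we are given an absolutely irreducible $\rho$ over such an extension.

Since $\Gamma$ is finitely generated, the conjugates of $\rho$ under $\mathrm{Gal}(\bar k/k)$ have finitely many residual determinants. Each of these has finitely many semisimple lifts. After enlarging $k$, we may therefore assume that $\pi_1(X)=\Gamma\rtimes\hat{\mathbb Z}$ and that Frobenius fixes the class of $\rho$.

Enlarging the coefficients, choose an intertwiner of determinant $1$. It normalizes the order spanned by $\rho(\Gamma)$, so it lies in a compact group. Thus $\rho$ extends to a continuous representation of $\pi_1(X)$, whose determinant has finite order by 5.1. By [Cre87] this extension corresponds to an irreducible unit-root $F$-isocrystal, which is overconvergent as $X$ is proper.

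We now argue as Koshikawa does in [Kos17]. By Lemma 5.3, the companions in 5.4 are isoclinic. Their determinants have finite order, so they are unit-root. The Frobenius eigenvalues of $\rho$ thus have absolute value $1$ at all places, and they have bounded degree. So they are $n$-th roots of unity for a fixed $n$.

By Chebotarev's theorem, the same holds for the eigenvalues of all elements of the Zariski closure of $\rho(\pi_1(X))$. Its identity component is therefore unipotent, and so trivial by irreducibility. $\square$

This completes the proof of Theorem 1.2.

*Proof of Theorem 1.3.* Let $\mathcal B$ be the locally free crystal defined by a $\mathcal D$-stable lattice, pulled back to $X_{\bar k}$. Call a section *constant* if it is killed by the left ideal $\mathcal D^+$ of operators $P$ with $P(1)=0$. We show by induction on $n$ that $\mathcal B/p^n$ has a basis of constant sections on some finite étale cover. For $n=1$ this follows from Theorem 1.1.

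Let $y$ be a constant section of $\mathcal B/p^n$ on a connected cover $Y$. Its local lifts $\tilde y$ to $\mathcal B/p^{n+1}$ form a torsor under $\bar{\mathcal B}=\mathcal B/p$. The $\mathcal D$-linear maps
$$\mathcal D^+\to\bar{\mathcal B},\qquad P\mapsto p^{-n}P\tilde y,$$
make the associated extension of $\mathcal O_Y$ by $\bar{\mathcal B}$ an extension of stratified bundles. This does not depend on the local lift of $Y$. Indeed, the gluing maps of the crystal change $\tilde y$ by an element of $p\,\mathcal D^+\tilde y$, which is zero modulo $p^{n+1}$. By Theorem 1.1 the extension splits on a further finite étale cover. There $y$ lifts to a constant section, which completes the induction.

The constant sections in the resulting tower define a continuous representation $\Gamma\to\mathrm{GL}_r(W(\bar k))$. It has finite image by Theorem 1.2, and $\mathcal B$ is trivial on the cover defined by its kernel. $\square$

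**5.6.** We end with two comments on the scope of these results.

First, $X$ is assumed to be defined over a finite field, although the stratified bundles in Theorem 1.1 are not. We use this in Corollary 2.5 and Lemmas 3.4 and 4.1. Our argument does not bound the degree of the symmetric differential it produces. So specialization does not extend the theorems to varieties over arbitrary fields of characteristic $p$, and we leave that case open.

Second, as over $\mathbb C$, we do not prove that $\mathfrak S$ makes the fundamental group finite. Esnault asks in [Esn12, §5.4] whether $\Gamma$ is finite whenever all stratified bundles have finite monodromy. By Theorem 1.1, a positive answer would give this implication over $\bar{\mathbb F}_p$.
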